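# Striated regularity and the transition threshold of the plane Couette flow for rough vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the transition threshold problem for the Navier–Stokes equations with viscosity $\nu$ near the Couette flow on $\mathbb T\times\mathbb R$. Vorticity perturbations are known to be damped when their size is about $\nu^{1/2}$ in $L^2$, or $\nu^{1/3}$ in Sobolev spaces of high enough order. We prove that, up to a logarithm, the first condition need only hold on each strip of width $\nu^{1/3}$ separately. In particular, the exponent $1/3$ is valid for merely bounded vorticity. Together with a matching example, this determines the threshold exponent in $L^2\cap L^p$ for all $2\le p\le\infty$, and in $H^s$ for all $0\le s\le 1/2$. The proof propagates regularity along one vector field that moves with the fluid.

## 1. Introduction

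We consider perturbations $(y,0)+u$ of the Couette flow on $\mathbb T\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. The vorticity $\omega$ of the perturbation solves
$$
\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=(-\partial_y,\partial_x)\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_0. \tag{$C_\nu$}
$$
Here $\Delta^{-1}$ is convolution with $\frac1{4\pi}\log(2\cosh y-2\cos x)$. We always take $\omega_0\in L^1\cap L^2$. It is classical that $(C_\nu)$ then has a unique global solution in $C(\mathbb R_+;L^1\cap L^2)$, which depends continuously on $\omega_0$. We write $\bar g$ for the average of $g$ in $x$, $g_{\neq}=g-\bar g$, and $\|\cdot\|_q$ for the $L^q$ norm.

The linearized equation exhibits *enhanced dissipation* and *inviscid damping*: with $\mathcal B=L^2$,
$$
\|\omega_{\neq}(t)\|_2\le Ce^{-c\nu^{1/3}t}\|\omega_0\|_{\mathcal B},\qquad \|u_{\neq}\|_{L^2(\mathbb R_+;L^2)}\le C\|\omega_0\|_{\mathcal B}. \tag{1.1}
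$$
The *transition threshold problem* [3, 12] asks how small $\omega_0$ must be for this behaviour to survive the nonlinearity. Given a space $\mathcal B\subset L^2$, let $\gamma(\mathcal B)$ be the infimum of those $\gamma$ for which $\|\omega_0\|_{\mathcal B}\le\nu^\gamma$ implies (1.1) for all small $\nu$, with constants independent of $\nu$.

The answer depends on regularity. For Gevrey data, Bedrossian, Masmoudi and Vicol [4] showed that a smallness condition independent of $\nu$ suffices. In Sobolev spaces, Bedrossian, Vicol and Wang [5] obtained the exponent $1/2$. Masmoudi and Zhao [13] improved it to $1/3$ for very regular data, and Wei and Zhang [15] reached $1/3$ with only a few derivatives. At the rough end, Masmoudi and Zhao [12] obtained $1/2$ for $L^2$ data with a logarithm of a derivative in $x$. Li, Masmoudi and Zhao [11] showed that $1/2$ is optimal when no regularity in $y$ beyond $L^2$ is assumed.

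This leaves the question of how the exponent passes from $1/2$ to $1/3$, and of the least regularity at which $1/3$ is valid. To our knowledge, neither has been determined, and the exponent $1/3$ has not been reached without derivatives of the vorticity.

We approach the question through *striated regularity*, introduced for vortex patches by Chemin [6] and carried over to viscous flows by Danchin [7]. Our model is the work of Danchin and Zhang [8] on Boussinesq temperature patches. They differentiate the solution along a vector field $Z$ tangent to the level sets of a transported function. Such a field obeys
$$
\partial_tZ+\mathbf u\cdot\nabla Z=\partial_Z\mathbf u,
$$
where $\mathbf u$ is the full velocity. Thus $\partial_Z$ commutes with transport, and its commutator with the Laplacian is handled by parabolic smoothing.

Here we start from $Z=\partial_x$. To retain enhanced dissipation, the slope of $Z$ must stay below $\nu^{1/3}$ for a time $\nu^{-1/3}$. That slope is driven by $\partial_xu^2$, which may itself have size close to $\nu^{1/3}$, so a direct estimate loses a factor $\nu^{-1/3}$. However, vorticity lying on a distant level curve sweeps past quickly. We use this to write $\partial_xu^2$ as the transport-diffusion operator applied to a small function, plus a small error. That function gives the slope of $Z$.

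Our main result is the following.

**Theorem 1.1.** *There are absolute constants $\varepsilon_0,c,C>0$ with the following property. Let $0<\nu\le1/8$, and let $\omega_0\in L^1\cap L^2$ satisfy*
$$
\sup_{y_0\in\mathbb R}\|\omega_0\|_{L^2(\mathbb T\times[y_0,\,y_0+\nu^{1/3}])}\le\varepsilon_0\,\nu^{1/2}|\log\nu|^{-4}. \tag{1.2}
$$
*Then, for all $t\ge0$ and all $q\in[2,\infty]$ such that $\omega_0\in L^q$,*
$$
\|\omega_{\neq}(t)\|_q\le Ce^{-c\nu^{1/3}t}\|\omega_0\|_q,\qquad \|u_{\neq}\|_{L^2(\mathbb R_+;L^2)}\le C\|\omega_0\|_2. \tag{1.3}
$$
*For $t\ge\nu^{-1/3}$, the first bound also holds for $\partial_x\omega$.*

Two features of the statement are worth noting.

- Condition (1.2) holds if $\|\omega_0\|_\infty\le c\,\nu^{1/3}|\log\nu|^{-4}$. This covers vortex patches of that amplitude on any set of finite measure.
- No global norm has to be small. The assumption $\omega_0\in L^1\cap L^2$ is only qualitative.

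The power of $\nu$ in (1.2) cannot be lowered, because a slightly stronger vortex resists the shear.

**Theorem 1.2.** *There are absolute constants $A_0,c>0$ such that, if $A_0\le A\le\nu^{-1/3}$ and*
$$
\omega_0=-A\nu^{1/3}(1+\cos x)\exp(-\nu^{-2/3}y^2),
$$
*then*
$$
\|\omega_{\neq}(t)\|_2\ge\|u_{\neq}(t)\|_2\ge\tfrac12\|u_{\neq}(0)\|_2\ge cA\nu^{2/3}\qquad\text{for }0\le t\le cA\nu^{-1/3}.
$$

Combining the two theorems answers the question above.

**Corollary 1.3.** *We have*
$$
\gamma(L^2\cap L^p)=\frac13+\frac1{3p}\quad(2\le p\le\infty),\qquad \gamma(H^s)=\frac12-\frac s3\quad\Big(0\le s\le\frac12\Big).
$$
*For $s\geq0$, the inequality $\gamma(H^s)\le1/3$ therefore holds if and only if $s\ge1/2$.*

The scope of these results is limited in three ways.

- We do not claim that the power of the logarithm in (1.2) is optimal. For regular data, [13, 15] need no logarithm.
- For $s>1/2$ we obtain only the upper bound $\gamma(H^s)\le1/3$.
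- Size is measured on the vorticity alone. The example in Theorem 1.2 has nonzero circulation, so $\bar u$ is bounded but not square integrable.

Section 2 contains the rescaling and the linear estimates. We construct the vector field and propagate striated regularity in Section 3, and deduce Theorem 1.1 in Section 4. Section 5 proves Theorem 1.2 and the corollary. Two commutator lemmas are proved in the Appendix.

## 2. Notation and linear estimates

Set $h=\nu^{1/3}$ and $\ell=|\log\nu|$. The letters $c,C$ denote positive absolute constants. Until Subsection 4.4 we assume $0\neq\omega_0\in C_c^\infty$. On bounded time intervals, $\omega$ is then smooth and rapidly decreasing with all its derivatives, and $u$ is bounded with all its derivatives.

Define $f,U,E$, functions of $t$ and $z=(x,v)$, by
$$
\omega(t,x,y)=hf(ht,x,y/h),\qquad u(t,x,y)=(hU,h^2E)(ht,x,y/h).
$$
With $\nabla_h=(h\partial_x,\partial_v)$ and $\Delta_h=\nabla_h\cdot\nabla_h$, the equation becomes
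$$
\mathcal Lf=0,\qquad \mathcal L:=\partial_t+(v+U)\partial_x+E\partial_v-\Delta_h,\qquad U_x+E_v=0. \tag{2.1}
$$
This kinetic form is familiar from the theory of vorticity defects [1]. We shall use the rules
$$
\mathcal L(gk)=g\mathcal Lk+k\mathcal Lg-2\nabla_hg\cdot\nabla_hk,\qquad \mathcal LF(g)=F'(g)\mathcal Lg-F''(g)|\nabla_hg|^2.
$$
A *subsolution* is a function $g\ge0$ with $\mathcal Lg\le0$. Its $L^q$ norms, $1\le q\le\infty$, do not increase.

For a second point $z_*=(x_*,v_*)$, write $g_*=g(t,z_*)$ and
$$
X=x-x_*\in[-\pi,\pi],\quad V=v-v_*,\quad Y=hV,\quad d=|X|+|Y|,\quad \kappa=d^{-1}e^{-|Y|/2}.
$$
Kernels are always evaluated at $(X,Y)$. The Biot–Savart law reads $(U,E)=(-\Psi_v,\Psi_x)$, where
$$
\Psi=\int\Big(G+\frac{|Y|}{4\pi}\Big)f_*\,dz_*,\qquad \Delta_h\Psi=hf,
$$
$$
G=\frac1{2\pi}\log|1-e^{iX-|Y|}|=-\frac1{2\pi}\sum_{k\ge1}\frac{\cos kX}{k}e^{-k|Y|}.
$$
Let $G_1$ be the primitive of $G$ in $X$ with zero mean. The kernels $G_1,G,G_X$ all have zero mean in $X$, and the explicit formulas give
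$$
\begin{gathered}
(1+|Y|)|\nabla G|+d|\nabla G_X|\le C\kappa,\\
\|G(\cdot,Y)\|_{L^2(\mathbb T)}+|G_1|+d|\nabla G_1|\le Ce^{-|Y|/2}.
\end{gathered} \tag{2.2}
$$

Put $\Lambda=\|(U_x,h^{-1}U_v,hE_x,E_v)\|_\infty$, so that
$$
|U-U_*|+h|E-E_*|\le C\Lambda d. \tag{2.3}
$$
Let $\Lambda_{\neq}$ be the same quantity with $U_{\neq}$ in place of $U$. As in [6], regularity of the vorticity in one direction controls the Lipschitz norm of the velocity.

**Lemma 2.1.** *For $0<a\le1$,*
$$
\Lambda\le C\log(e/a)\big(\|f\|_\infty+a\|f_x\|_\infty\big),\qquad \Lambda_{\neq}\le C\|f_x\|_\infty.
$$

*Proof.* In the variables $(x,hv)$, the vector $\partial_x(U,hE)$ is the convolution of $f_x$ with $(-G_Y,G_X)$. By (2.2),
$$
\int|\nabla G|\,dY\le C\log(2\pi/|X|),\qquad\int|\nabla G_X|\,dY\le C/|X|.
$$
Estimate the region $|X|\le a$ directly, and integrate by parts in $X$ on its complement. This bounds $U_x$ and $hE_x$. The other entries are $E_v=-U_x$ and $h^{-1}U_v=hE_x-f$. For the second inequality, apply the first to $f_{\neq}$ with $a=1$. ∎

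The next proposition shows what is gained from a field $Z=\partial_x+m\partial_v$ that is transported up to a small error. Its smoothing part uses a pointwise version of the functional of Hérau [10], in the spirit of [2]. For linear shear flows, related commuting vector fields appear in [9, 16].

**Proposition 2.2.** *There are absolute constants $\delta_0,C_1>0$ such that the following holds. Let $T\ge h$, and let $J=[t_0,t_1]$ have length at most $T$. Assume that on $J$ we have $T\Lambda\le\delta_0$ and*
$$
E_x=\mathcal Lm+r,\qquad T|m|+T^{3/2}|\nabla_hm|+T^2|r|\le\delta\le\delta_0. \tag{2.4}
$$
*If $\mathcal Lg=0$ and $2\le q\le\infty$, then*
$$
\sup_J\|g_x\|_q\le C_1\big(\|g_x(t_0)\|_q+\delta T^{-1}\|g_v(t_0)\|_q\big). \tag{2.5}
$$
*If moreover $t_1=t_0+T$, then*
$$
T^{1/2}\|g_v(t_1)\|_q+T^{3/2}\|g_x(t_1)\|_q\le C_1\|g(t_0)\|_q. \tag{2.6}
$$

Here $g$ is smooth and rapidly decreasing. For (2.5) with $q=\infty$, it is enough that its space derivatives be bounded.

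*Proof.* Differentiating the equation gives
$$
\mathcal Lg_x=-U_xg_x-E_xg_v,\qquad \mathcal Lg_v=-(1+U_v)g_x-E_vg_v. \tag{2.7}
$$
The large coefficient $E_x$ cancels in the equation for $\partial_Zg=g_x+mg_v$:
$$
\mathcal L\partial_Zg=-\big(U_x+m(1+U_v)\big)g_x-(r+mE_v)g_v-2\nabla_hm\cdot\nabla_hg_v.
$$
Set $\xi=T^{1/2}g_v$, $\zeta=T^{3/2}\partial_Zg$ and $\widetilde\nabla=T^{1/2}\nabla_h$. Since $T^{3/2}g_x=\zeta-Tm\xi$ and $|U_v|\le h\Lambda\le\delta_0$, we get
$$
|T\mathcal L\xi+\zeta|\le C\delta_0(|\xi|+|\zeta|),\qquad |T\mathcal L\zeta|\le C\delta_0|\zeta|+C\delta(|\xi|+|\widetilde\nabla\xi|).
$$
The dissipation of $\xi$ absorbs the last term, and so
$$
T\mathcal L(\zeta^2+\delta^2\xi^2)\le C(\zeta^2+\delta^2\xi^2).
$$
Taking $L^{q/2}$ norms yields (2.5).

For (2.6), let $s=(t-t_0)/T$ and $\eta=s\zeta$. The form $Q=\xi^2+\xi\eta+\frac3{10}\eta^2$ is positive definite, and
$$
Q-\eta\,\partial_\xi Q+\eta\,\partial_\eta Q=\xi^2-\tfrac1{10}\eta^2.
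$$
As $T\mathcal L(g^2)\le-2\xi^2$, it follows that
$$
T\mathcal L(g^2+sQ)\le-\xi^2-\tfrac1{10}\eta^2-cs|\widetilde\nabla\xi|^2+C\delta_0\big(\xi^2+\eta^2+s|\widetilde\nabla\xi|^2\big).
$$
For small $\delta_0$, the function $g^2+sQ$ is a subsolution. Comparing its $L^{q/2}$ norms at $s=0$ and $s=1$ gives (2.6). ∎

We fix an absolute constant $T_0\ge2$ such that
$$
2\pi C_1T_0^{-3/2}\le1/4. \tag{2.8}
$$

## 3. Propagation of striated regularity

Let $w(\sigma)=(1+\sigma^2)^{-1}$, and note that $|w'|\le w$ and $|w''|\le Cw$. With $\tau=\min(t,1)$, define
$$
N(t)^2=\sup_{v_0\in\mathbb R}\int w(v-v_0)f^2\,dz,\qquad \rho(t)=\sqrt{\tau(\tau+h)},
$$
$$
\Gamma(t)=\tau^{1/2}\big(\|f_v\|_\infty+(\tau+h)\|f_x\|_\infty\big),\qquad \mathcal M(t^*)=\sup_{t\le t^*}\big(N+\rho\|f\|_\infty+\rho\Gamma\big).
$$
Hypothesis (1.2) gives $\mathcal M(0)=N(0)\le C\varepsilon_0\ell^{-4}$. The aim of this section is the following bound.

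**Proposition 3.1.** *If $\varepsilon_0$ is small enough, then $\mathcal M(t^*)\le CN(0)$ for all $t^*\ge0$.*

Since $\mathcal M$ is continuous, it suffices to prove the bound under the assumption
$$
\mathcal M:=\mathcal M(t^*)\le\varepsilon_1\ell^{-4}, \tag{3.1}
$$
where $\varepsilon_1$ is a small absolute constant. We write $\beta=\ell^2\mathcal M$.

An interval $I=[t_0,t_0+T]\subset[0,t^*]$ is called *admissible* if $h\le T\le T_0\min(t_0,1)$. On such an interval, the definition of $\mathcal M$ and Lemma 2.1 with $a=\min(1,T^{3/2})$ give
$$
T\|f\|_\infty+T^{3/2}\|\nabla_hf\|_\infty+T^{5/2}\|f_x\|_\infty\le C\mathcal M,\qquad T\Lambda\le C\ell\mathcal M. \tag{3.2}
$$

### 3.1. The level-set function and a two-point multiplier

On an admissible interval, let $P=v+\phi$ solve
$$
\mathcal LP=0,\qquad P(t_0)=v.
$$
Thus $\mathcal L\phi=-E$, and $\phi$ is bounded with all its space derivatives. The level curves of $P$ play the role of the horizontal streamlines.

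Fix $\lambda$ with $T^{1/2}\le\lambda\le T_0^{1/2}$, and put
$$
\langle\sigma\rangle=\lambda+|\sigma|,\qquad\theta(\sigma)=\frac{\sigma}{\sigma^2+\lambda^2},\qquad H(\sigma)=H_1(\sigma/\lambda).
$$
Here $H_1$ is a fixed smooth nondecreasing function with even derivative, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Writing $g^\sigma=g(t,x,v-\sigma)$, define
$$
\Theta(t,z,z_*)=\int_{\mathbb R}\theta'(\sigma)H(P^\sigma-P_*)\,d\sigma.
$$
When $P=v$, this equals $\Theta_0(V):=(\theta*H')(V)$. In general $\Theta$ is a regularized reciprocal of the number $\widehat V$ defined by
$$
P(t,x,v-\widehat V)=P(t,z_*).
$$
This number is the signed vertical distance from $z$ to the level curve through $z_*$. Because it is measured at a fixed $x$, the large derivative $E_x$ does not enter the evolution of $\Theta$.

For functions of $(t,z,z_*)$, set $D=\nabla_{h,z}+\nabla_{h,z_*}$ and
$$
\mathcal L_2=\partial_t+(v+U)\partial_x+E\partial_v+(v_*+U_*)\partial_{x_*}+E_*\partial_{v_*}-D\cdot D.
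$$
The following two lemmas are proved in the Appendix. The first is a normal form identity in the sense of Shatah [14], written in physical space.

**Lemma 3.2.** *Let $K\in\{G_X,G,G_1\}$ and $m=\int K\Theta f_*\,dz_*$. Then*
$$
\partial_x\int Kf_*\,dz_*=\mathcal Lm+r,\qquad r=r_1+r_2+r_3+r_4,
$$
*where*
$$
\begin{aligned}
r_1&=\int K\,\partial_{x_*}\big((1-V\Theta)f_*\big)\,dz_*,\\
r_2&=-\int K\,\big((U-U_*)\partial_{x_*}+(E-E_*)\partial_{v_*}\big)(\Theta f_*)\,dz_*\\
&=-\int\big((U-U_*)K_X+h(E-E_*)K_Y\big)\Theta f_*\,dz_*,\\
r_3&=-\int K(\mathcal L_2\Theta)f_*\,dz_*,\qquad r_4=2\int K\,D\Theta\cdot(\nabla_hf)_*\,dz_*.
\end{aligned}
$$
*Moreover, $\nabla_hm=\int K\big(f_*D\Theta+\Theta(\nabla_hf)_*\big)\,dz_*$.*

**Lemma 3.3.** *Let $J=[t_0,t_1]\subset I$, and assume that*
$$
\mu:=\sup_J\big(T\|\phi_x\|_\infty+\|\phi_v\|_\infty\big)\le1/2.
$$
*Then, on $J$,*
$$
|V-\widehat V|\le\min\big(|X|/T,\ 2\|\phi\|_\infty\big),\qquad \int\frac{\kappa}{\langle\widehat V\rangle}\,dz_*\le C\ell^2, \tag{3.3}
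$$
$$
|\Theta|\le\frac C{\langle\widehat V\rangle},\qquad|1-V\Theta|\le C\,\frac{\lambda+|V-\widehat V|}{\langle\widehat V\rangle}, \tag{3.4}
$$
$$
T|\partial_{x_*}\Theta|+|D\Theta|\le\frac{C\mu}{\langle\widehat V\rangle^2},\qquad|\mathcal L_2\Theta|\le C\,\frac{\mu/T+\|E_v\|_\infty}{\langle\widehat V\rangle}. \tag{3.5}
$$
*Furthermore,*
$$
\langle V\rangle^2|\Theta-\Theta_0|\le
\begin{cases}
C\|\phi\|_\infty&\text{if }\lambda=1\text{ and }\|\phi\|_\infty\le1,\\
C\mu&\text{if }T=\lambda^2=T_0.
\end{cases} \tag{3.6}
$$
*If $\lambda\ge1$, the Fourier transform of $\Theta_0$ is bounded by $C$, and*
$$
|\Theta_0|\le C|V|\langle V\rangle^{-2},\qquad|\Theta_0'|+|1-V\Theta_0|\le C\langle V\rangle^{-2}. \tag{3.7}
$$

### 3.2. A priori estimates for the vector field

**Proposition 3.4.** *On every admissible interval, $\mu\le C\beta$, and the hypotheses of Proposition 2.2 hold with $\delta=C\beta$.*

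*Proof.* Work on a subinterval $J=[t_0,t_1]$ on which $\mu\le1/2$. Take $K=G_X$ and $\lambda=T^{1/2}$ in Lemma 3.2, so that $E_x=\mathcal Lm+r$. By (2.2), (2.3) and Lemma 3.3,
$$
\begin{aligned}
|m|&\le C\ell^2\|f\|_\infty,\\
|\nabla_hm|&\le C\ell^2\big(\lambda^{-1}\|f\|_\infty+\|\nabla_hf\|_\infty\big),\\
|r_2|&\le C\ell^2\Lambda\|f\|_\infty,\\
|r_3|+|r_4|&\le C\ell^2\big((\mu/T+\|E_v\|_\infty)\|f\|_\infty+\mu\lambda^{-1}\|\nabla_hf\|_\infty\big).
\end{aligned} \tag{3.8}
$$

To treat $r_1$, we split $K=\chi K+(1-\chi)K$. If $T\le1$, let $\chi(X)$ be a cutoff equal to $1$ for $|X|\le T^{3/2}$, supported in $|X|\le2T^{3/2}$, with $|\chi'|\le CT^{-3/2}$. If $T>1$, let $\chi=1$.

On the support of $\chi$ we have $|V-\widehat V|\le C\lambda$. Hence
$$
|1-V\Theta|\le C\lambda\langle\widehat V\rangle^{-1},\qquad|V\partial_{x_*}\Theta|\le C\mu T^{-1}\langle\widehat V\rangle^{-1}.
$$
The contribution of $\chi K$ to $r_1$ is therefore at most
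$$
C\ell^2\big(\lambda\|f_x\|_\infty+\mu T^{-1}\|f\|_\infty\big). \tag{3.9}
$$
On the support of $1-\chi$ we have $\lambda\le|X|/T$, and thus
$$
|\partial_X((1-\chi)K)|\le C\kappa/|X|,\qquad|1-V\Theta|\le C|X|T^{-1}\langle\widehat V\rangle^{-1}.
$$
After integration by parts, this part contributes at most $C\ell^2T^{-1}\|f\|_\infty$.

In view of (3.2), we have proved (2.4) on $J$ with $\delta=C\beta$. Now apply (2.5) to $P$, which gives $T\|\phi_x\|_\infty\le C_1\delta$. By (2.7),
$$
\mathcal L\phi_v=-(1+U_v)\phi_x-E_v(1+\phi_v),
$$
so the maximum principle yields
$$
\mu\le C\big(\delta+T\sup_J\|E_v\|_\infty\big). \tag{3.10}
$$
The right side is at most $C\beta<1/2$. By continuity we may take $J=I$. ∎

### 3.3. A priori estimates for the local enstrophy

**Proposition 3.5.** *On an admissible interval with $T\le1$,*
$$
\|\phi(t)\|_\infty\le C\beta,\qquad N(t)\le e^{C(T+\beta)}N(t_0).
$$

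*Proof.* Set
$$
\mathcal N(t,v_0)=\int w(P-v_0)f^2\,dz,\qquad\mathcal D(t,v_0)=\int w(P-v_0)|\nabla_hf|^2\,dz.
$$
Since $\mathcal LP=\mathcal Lf=0$ and $|\nabla_hP|\le2$,
$$
\partial_t\mathcal N=-\int\big(w''|\nabla_hP|^2f^2+2w|\nabla_hf|^2+4w'f\,\nabla_hP\cdot\nabla_hf\big)dz\le C\mathcal N-\mathcal D. \tag{3.11}
$$
Thus $\mathcal N\le e^{CT}N(t_0)^2$. As $w(v-v_0)\le e^{\|\phi\|_\infty}w(P-v_0)$, the second assertion follows from the first.

We also record a pointwise consequence of (3.11). The function $n(t,z)=\mathcal N(t,P(t,z))$ satisfies $0\le n\le C\mathcal M^2$ and
$$
\mathcal Ln=\partial_t\mathcal N-\partial_{v_0}^2\mathcal N\,|\nabla_hP|^2\le C\mathcal M^2-\mathcal D(t,P). \tag{3.12}
$$

To bound $\phi$, we argue for as long as $\|\phi\|_\infty\le1$. Take $K=G$ and $\lambda=1$ in Lemma 3.2. Then $\mathcal L(\phi+m)=-r$, and $\langle\widehat V\rangle$ is comparable to $\langle V\rangle$. Summing over unit strips gives
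$$
\int e^{-|Y|/2}\langle V\rangle^{-1}\|f(t,\cdot,v_*)\|_{L^2(\mathbb T)}\,dv_*\le C\ell N(t).
$$
By the Cauchy–Schwarz inequality in $x_*$, (2.2), (2.3) and Lemma 3.3, we get
$$
|m|+T|r_2|+T|r_3|\le C\ell\mathcal M,\qquad|r_4|\le C\,\mathcal D(t,P)^{1/2}.
$$
Also $r_1=\int G_X(1-V\Theta)f_*\,dz_*$, so $|r_1|\le C\ell^2\|f\|_\infty\le C\beta/T$.

Since $C\mathcal D^{1/2}\le\mathcal D/\mathcal M+C^2\mathcal M$, inequality (3.12) gives
$$
\mathcal L\big(\pm(\phi+m)+n/\mathcal M\big)\le C\beta/T.
$$
The maximum principle yields $\|\phi\|_\infty\le C\beta<1$. The bound therefore holds on the whole interval. ∎

### 3.4. Completing the proof of Proposition 3.1

*First step: the initial layer $t\le2h$.* We have $|E|\le C\int\kappa|f_*|\,dz_*$. The region $|V|\le1$ contributes at most $C\ell\|f\|_\infty$. On the rest we use $\|\kappa\|_{L^2_X}\le C|Y|^{-1/2}e^{-|Y|/2}$ and sum over unit strips. This gives
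$$
\|E\|_\infty\le C\big(\ell\|f\|_\infty+h^{-1}N\big)\le C\mathcal M\big(\ell(th)^{-1/2}+h^{-1}\big).
$$
The integral of the right side over $[0,2h]$ is at most $C\ell\mathcal M$. Repeating (3.11) with $v$ in place of $P$, and using $\mathcal Lv=E$, we obtain
$$
\frac d{dt}\int w(v-v_0)f^2\,dz\le C(1+\|E\|_\infty)\int w(v-v_0)f^2\,dz.
$$
Hence $N(t)\le CN(0)$ in this layer.

Next, Lemma 2.1 with $a=ht^{1/2}$ gives
$$
t\Lambda\le C\mathcal M(t/h)^{1/2}\log\big(e/(ht^{1/2})\big)\le C\ell\mathcal M.
$$
By (2.7), it follows that $\mathcal L|\nabla_hf|^2\le C(h^{-1}+\Lambda)|\nabla_hf|^2\le Ct^{-1}|\nabla_hf|^2$. For $t_1\le\min(2h,t^*)$ and a large absolute $C'$, the function
$$
C'f^2+(t-t_1/2)|\nabla_hf|^2
$$
is thus a subsolution on $[t_1/2,t_1]$. Consequently $\Gamma(t_1)\le C\|f(t_1/2)\|_\infty$.

*Second step: later times.* For $t\ge2h$, the interval $[t-\tau/2,t]$ is admissible. Proposition 3.4, estimate (2.6) and the first step give
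$$
\Gamma(t)\le C\|f(t-\tau/2)\|_\infty\qquad\text{for all }t\le t^*. \tag{3.13}
$$
For $2h\le t\le1$, apply Proposition 3.5 on $[t/2,t]$, $[t/4,t/2]$, and so on, until the left endpoint lies in $[h,2h)$. There are at most $C\ell$ such intervals, and their total length is at most $1$. Therefore
$$
N(t)\le Ce^{C\ell\beta}N(0)\le CN(0)\qquad\text{for }t\le\min(t^*,1).
$$

*Third step: the maximum norm.* Let $0<\alpha\le1$. Average $f$ over a rectangle of width $\alpha\tau^{1/2}(\tau+h)$ and height $\alpha\tau^{1/2}$, whose area is $\alpha^2\rho^2$. We find
$$
\rho\|f\|_\infty\le C\alpha^{-1}N+\alpha\rho\Gamma.
$$
Let $S$ be the supremum of $\rho\|f\|_\infty$ over $t\le\min(t^*,1)$. Since $\rho(t)\le2\rho(t-\tau/2)$, (3.13) gives
$$
S\le C\alpha^{-1}N(0)+C\alpha S.
$$
Choosing $\alpha$ small, we get $S\le CN(0)$. For $t\ge1$, the maximum principle gives
$$
N(t)\le C\|f(t)\|_\infty\le C\|f(1)\|_\infty\le CN(0).
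$$
Using (3.13) once more, we conclude that $\mathcal M\le CN(0)$. ∎

## 4. Enhanced dissipation and inviscid damping

From now on $\mathcal M=\sup_{t^*}\mathcal M(t^*)\le C\varepsilon_0\ell^{-4}$, and the results of Section 3 hold on all admissible intervals.

### 4.1. A refined estimate for the vector field

The mean $\bar f$ does not decay exponentially. We therefore need to show that the slope of $Z$ is controlled by $f_x$ alone.

**Lemma 4.1.** *Let $I=[t_0,t_0+T_0]$ with $t_0\ge1$. Then (2.4) holds on $I$ with $\delta\le C\ell^2\|f_x(t_0)\|_\infty$.*

*Proof.* Keep $m$ and $r$ from Proposition 3.4, and let $\delta$ be the least constant in (2.4). Put
$$
b=\sup_I\|f_x\|_\infty,\qquad R=\ell^2(b+\mu\mathcal M).
$$
We have $\|f_{\neq}\|_\infty+\Lambda_{\neq}\le Cb$, and $\langle\widehat V\rangle$ is comparable to $\langle V\rangle$. We claim that $\delta\le CR$.

Since $K=G_X$ has zero mean in $X$,
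$$
m=\int K\Theta_0(f_{\neq})_*\,dz_*+\int K(\Theta-\Theta_0)f_*\,dz_*,
$$
$$
\nabla_hm=\int K\Theta_0(\nabla_hf_{\neq})_*\,dz_*+\int K\big(f_*D\Theta+(\Theta-\Theta_0)(\nabla_hf)_*\big)dz_*.
$$
In the term containing $\partial_vf_{\neq}$, we integrate by parts. By (2.2), (3.7) and $h|V|\le d$, we have $|\partial_V(K\Theta_0)|\le C\kappa\langle V\rangle^{-2}$. Together with (3.5) and (3.6), this gives $|m|+|\nabla_hm|\le CR$.

Here $\chi=1$, so (3.9) gives $|r_1|\le CR$. Since $\|E_v\|_\infty\le Cb$, (3.8) gives $|r_3|+|r_4|\le CR$.

For $r_2$, split $(U,E)$ into the divergence-free fields $(U_{\neq},E)$ and $(\bar U,0)$. By the second formula for $r_2$, the former contributes at most $C\ell^2\Lambda_{\neq}\mathcal M$. For the latter we use the first formula, together with
$$
|\bar U-\bar U_*|\le|Y|\,\|f\|_\infty,\qquad|\partial_{x_*}(\Theta f_*)|\le C(b+\mu\mathcal M)\langle V\rangle^{-1}.
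$$
Thus $|r_2|\le CR$, and the claim is proved.

By (3.10), $\mu\le C(\delta+b)$. Since $\ell^2\mathcal M$ is small, the claim implies $\delta\le C\ell^2b$. Finally, (2.5) gives
$$
b\le C\|f_x(t_0)\|_\infty+C\ell^2\mathcal Mb,
$$
and the last term can be absorbed. ∎

### 4.2. Enhanced dissipation

Let $t_n=1+nT_0$, and let $\delta^{(n)}$ be the constant given by Lemma 4.1 on $[t_n,t_{n+1}]$. On that interval, split $f$ into the two solutions of $\mathcal Lg=0$ with data $f_{\neq}(t_n)$ and $\bar f(t_n)$. Apply (2.6) to the first and (2.5) to the second. Using $\|f_{\neq}\|_q\le2\pi\|f_x\|_q$ and (2.8), we get
$$
\|f_x(t_{n+1})\|_q\le\tfrac14\|f_x(t_n)\|_q+C\delta^{(n)}\|f_v(t_n)\|_q. \tag{4.1}
$$
For $q=\infty$, the last term is at most $C\ell^2\mathcal M\|f_x(t_n)\|_\infty$. Hence $\|f_x(t_n)\|_\infty$ is at least halved at each step, and $\delta^{(n)}\le C2^{-n}$.

For general $q$, estimate (2.6) on $[t-\frac12,t]$ gives
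$$
\|f_x(t)\|_q+\|f_v(t)\|_q\le C\|f(0)\|_q\qquad(t\ge1).
$$
Inserting this in (4.1), we obtain $\|f_x(t_n)\|_q\le C2^{-n}\|f(0)\|_q$. Estimate (2.5) covers the intermediate times. For $t\le1$ we simply use $\|f_{\neq}\|_q\le2\|f(0)\|_q$. We have proved
$$
\begin{aligned}
\|f_x(t)\|_q&\le Ce^{-ct}\|f(0)\|_q\quad(t\ge1),\\
\|f_{\neq}(t)\|_q&\le Ce^{-ct}\|f(0)\|_q\quad(t\ge0).
\end{aligned} \tag{4.2}
$$

### 4.3. Inviscid damping

Let $(\cdot,\cdot)$ be the scalar product of $L^2(dz)$, and set
$$
\mathcal E=-(\Psi_{\neq},f)=-\iint Gff_*\,dz\,dz_*.
$$
In the original variables, $\|u_{\neq}\|_2^2=h^4\mathcal E$ and $\|\omega\|_2^2=h^3\|f\|_2^2$. The second estimate in (1.3) is therefore equivalent to
$$
\int_0^\infty\mathcal E\,dt\le C\|f(0)\|_2^2. \tag{4.3}
$$

Since $\|u_{\neq}\|_2\le\|\omega_{\neq}\|_2$, we have $0\le\mathcal E\le h^{-1}\|f_{\neq}\|_2^2$. By (4.2), this settles the times $t\le2h$ and $t\ge n_0$, for a suitable integer $n_0\le C\ell$. The remaining times are covered by at most $C\ell$ consecutive admissible intervals of length $T\le1$. These are the dyadic intervals $[2^{-j},2^{1-j}]$ with $h\le2^{-j}\le1/2$, followed by unit intervals.

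On each such interval $I$, take $K=G_1$ and $\lambda=1$. By (3.2) and Propositions 3.4 and 3.5,
$$
\mu+\|\phi\|_\infty+T\Lambda\le C\beta.
$$
Define
$$
B(t)g=\int G_1\Theta g_*\,dz_*,\qquad B_0g=\int G_1\Theta_0g_*\,dz_*.
$$
On the $k$-th Fourier mode in $x$, $k\neq0$, the operator $B_0$ is convolution with a bounded multiple of $k^{-2}e^{-h|k||V|}\Theta_0(V)$. The Fourier transform of $\Theta_0$ is bounded, and that of $e^{-h|k||V|}$ has $L^1$ norm independent of $h$ and $k$. Thus $B_0$ has norm at most $C$ on $L^2$. By (3.6) and Young's inequality, $B(t)-B_0$ has norm at most $C\beta$.

With $m=B(t)f$, Lemma 3.2 reads $\Psi_{\neq}=\mathcal Lm+r$. Integrating $\mathcal L(mf)$ in space gives
$$
\mathcal E=-\frac d{dt}(m,f)-(r,f)-2(\nabla_hm,\nabla_hf). \tag{4.4}
$$
We write
$$
r_1=\int G(1-V\Theta_0)f_*\,dz_*-\int GV(\Theta-\Theta_0)f_*\,dz_*.
$$
By (3.7), the first kernel has $L^1$ norm at most $C$. It has zero mean in $X$, so its contribution to $|(r,f)|$ is at most $C\|f_{\neq}\|_2^2$.

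For the other terms we use Young's inequality and $\int e^{-|Y|/2}\langle V\rangle^{-1}dV\le C\ell$. The second part of $r_1$ has $L^2$ norm at most $C\beta\ell\|f\|_2$. From (2.2), (2.3) and (3.5), we also get
$$
\|r_2\|_2+\|r_3\|_2\le C\beta\ell T^{-1}\|f\|_2,\qquad\|r_4\|_2\le C\beta\|\nabla_hf\|_2,
$$
$$
\|\nabla_hm\|_2\le C\|\nabla_hf\|_2+C\beta\|f\|_2.
$$
Integrate (4.4) over $I$, and replace $B(t)$ by $B_0$ at the endpoints. This gives
$$
\int_I\mathcal E\,dt\le-\big[(B_0f,f)\big]_{t_0}^{t_0+T}+C\beta\ell\|f(0)\|_2^2+C\int_I\big(\|f_{\neq}\|_2^2+\|\nabla_hf\|_2^2\big)dt.
$$
We now sum over the intervals. The first terms telescope, because $B_0$ does not depend on $I$. The second terms add up to at most $C\beta\ell^2\|f(0)\|_2^2$, and $\beta\ell^2=\ell^4\mathcal M\le1$. The last terms are controlled by (4.2) and by the enstrophy inequality $2\int_0^\infty\|\nabla_hf\|_2^2\,dt\le\|f(0)\|_2^2$. This proves (4.3).

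### 4.4. End of the proof of Theorem 1.1

Undoing the rescaling in (4.2) and (4.3) proves the theorem for data in $C_c^\infty$.

For general $\omega_0$, truncate it and convolve with a smooth probability density. These operations increase neither the left side of (1.2) nor any $L^q$ norm, and the resulting data converge to $\omega_0$ in $L^1\cap L^2$. For fixed $\nu$, the corresponding solutions converge in $L^1\cap L^2$, locally uniformly in time. The estimates pass to the limit by weak lower semicontinuity and Fatou's lemma. ∎

## 5. The transition threshold problem

### 5.1. A vortex that resists the shear

We prove Theorem 1.2 by the classical device of confining a vortex through its energy. The instability result of [11] concerns nearly the same thin scale, but rests on the growth of perturbations of a nearby shear flow.

Put $g=-f$. Then $g(0)=A(1+\cos x)e^{-v^2}$, and $g$ stays nonnegative and rapidly decreasing. The drift in (2.1) is $(\partial_v,-\partial_x)(v^2/2-\Psi)$. Consider
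$$
\mathcal H=\frac12\int v^2g\,dz-\frac12\int\Psi g\,dz=\frac12\int v^2g\,dz+\frac h{8\pi}\iint|V|gg_*\,dz\,dz_*-\frac12\mathcal E.
$$
The drift is tangent to the level sets of $v^2/2-\Psi$, so only diffusion changes $\mathcal H$:
$$
\frac{d\mathcal H}{dt}=\int\Big(\frac{v^2}2-\Psi\Big)\Delta_hg\,dz=\int(1+hg)g\,dz\le C(A+hA^2)\le CA.
$$
The first two terms in the second expression for $\mathcal H$ are nonnegative at all times, and at most $CA$ initially. Hence
$$
\mathcal E(t)\ge-2\mathcal H(t)\ge\mathcal E(0)-CA(1+t).
$$
On the other hand,
$$
\mathcal E(0)=\frac\pi2A^2\iint e^{-h|v-v_*|-v^2-v_*^2}\,dv\,dv_*\ge cA^2.
$$
If $A_0$ is large, then $\mathcal E(t)\ge\mathcal E(0)/4$ for $t\le cA$. Since $\|u_{\neq}\|_2^2=h^4\mathcal E$, Theorem 1.2 follows. ∎

### 5.2. Proof of Corollary 1.3

Let $\Sigma$ be a horizontal strip of width $h$. Hölder's inequality and the Sobolev embedding in the variable $y$ give
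$$
\|\omega_0\|_{L^2(\Sigma)}\le Ch^{\frac12-\frac1p}\|\omega_0\|_p,\qquad\|\omega_0\|_{L^2(\Sigma)}\le C_sh^s\|\omega_0\|_{H^s}\quad\Big(0\le s<\frac12\Big).
$$
Let $\gamma_*$ be the exponent stated in the corollary for the space $\mathcal B$. If $\gamma>\gamma_*$ and $\|\omega_0\|_{\mathcal B}\le\nu^\gamma$, then (1.2) holds for small $\nu$, and Theorem 1.1 gives (1.1). Thus $\gamma(\mathcal B)\le\gamma_*$. For $s\ge1/2$, embed $H^s$ in $H^{s'}$ and let $s'$ increase to $1/2$. This gives $\gamma(H^s)\le1/3$.

Conversely, take the datum of Theorem 1.2 with $A=|\log\nu|^2$. It satisfies
$$
\|\omega_0\|_{L^2\cap L^p}\le CA\nu^{\frac13+\frac1{3p}},\qquad\|\omega_0\|_{H^s}\le C_sA\nu^{\frac12-\frac s3}.
$$
If $\gamma<\gamma_*$, then $\|\omega_0\|_{\mathcal B}\le\nu^\gamma$ for small $\nu$. Were (1.1) true, evaluating it at $t=cA\nu^{-1/3}$ would give
$$
\nu^{2/3}\le C'e^{-c'|\log\nu|^2}
$$
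with $c',C'>0$ independent of $\nu$. This fails as $\nu\to0$. Hence $\gamma(\mathcal B)\ge\gamma_*$. ∎

## Appendix. Two-point commutator estimates

*Proof of Lemma 3.2.* Set $\Phi=\Theta f_*$, and take $z-z_*$ as the integration variable in the definition of $m$. A derivative of $m$ in $z$ then acts on $\Phi$ as the sum of the corresponding derivatives in $z$ and $z_*$. This gives the formula for $\nabla_hm$, and also
$$
\mathcal Lm=\int K\Big(\mathcal L_2\Phi+(V+U-U_*)\partial_{x_*}\Phi+(E-E_*)\partial_{v_*}\Phi\Big)dz_*.
$$
Since $\mathcal L_2f_*=0$, we have $\mathcal L_2\Phi=f_*\mathcal L_2\Theta-2D\Theta\cdot(\nabla_hf)_*$. Subtracting from $\int K\partial_{x_*}f_*\,dz_*$ gives the identity.

The second formula for $r_2$ follows by integration by parts, because $(U-U_*,E-E_*)$ is divergence-free in $z_*$. Its product with $K$ is bounded near $z_*=z$, so the singularity produces no boundary term. ∎

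*Proof of Lemma 3.3.* We have $1/2\le P_v\le3/2$, so $\widehat V$ is well defined.

*Proof of (3.3).* The definition of $\widehat V$ gives $V-\widehat V=\phi_*-\phi^{\widehat V}$, which is at most $2\|\phi\|_\infty$ in modulus. Also,
$$
\tfrac12|V-\widehat V|\le|P(x,v-\widehat V)-P(x,v_*)|=|P(x_*,v_*)-P(x,v_*)|\le\mu|X|/T.
$$
As $h\le T$, it follows that $|X|+h|\widehat V|\le2d$. For fixed $z$ and $x_*$, the derivative of $v_*\mapsto\widehat V$ has modulus between $1/3$ and $3$. Changing variables and integrating in $X$, we obtain
$$
\int\frac\kappa{\langle\widehat V\rangle}dz_*\le C\int_0^\infty\log\Big(1+\frac\pi{h\sigma}\Big)\frac{d\sigma}{\lambda+\sigma}\le C\ell^2,
$$
since $h^{1/2}\le\lambda\le T_0^{1/2}$.

*Proof of (3.4).* Integration by parts in $\sigma$ gives
$$
\Theta=\int\theta(\sigma)\,H'(P^\sigma-P_*)\,(P_v)^\sigma\,d\sigma.
$$
This is an average of $\theta$ against a probability density supported in $|\sigma-\widehat V|\le2\lambda$. On that set, $\langle\sigma\rangle$ is comparable to $\langle\widehat V\rangle$. Now use $|\theta|\le C/\langle\sigma\rangle$ and
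$$
|1-V\theta(\sigma)|\le|1-\sigma\theta(\sigma)|+|V-\sigma|\,|\theta(\sigma)|.
$$

*Proof of (3.5).* In the definition of $\Theta$, all derivatives fall on $H$. They restrict $\sigma$ to the same interval of length $4\lambda$, on which
$$
|\theta'|\le C\langle\widehat V\rangle^{-2},\qquad|H'|\le C\lambda^{-1},\qquad|H''|\le C\lambda^{-2}.
$$
The first estimate follows from $|\partial_{x_*}P_*|\le\mu/T$ and
$$
|D(P^\sigma-P_*)|=|(\nabla_h\phi)^\sigma-(\nabla_h\phi)_*|\le2\mu.
$$
For the second, note that $\mathcal L_2P_*=0$, whereas
$$
\mathcal L_2P^\sigma=(\sigma+U-U^\sigma)(P_x)^\sigma+(E-E^\sigma)(P_v)^\sigma.
$$
Since $|U_v|\le h\Lambda\le1$, the right side is bounded by $C|\sigma|(\mu/T+\|E_v\|_\infty)$. We conclude from
$$
\mathcal L_2H(P^\sigma-P_*)=H'\,\mathcal L_2P^\sigma-H''\,|D(P^\sigma-P_*)|^2
$$
and $\lambda^2\ge T$.

*Proof of (3.6).* We have
$$
\Theta-\Theta_0=\int\theta'(\sigma)\big(H(V-\sigma+\phi^\sigma-\phi_*)-H(V-\sigma)\big)d\sigma.
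$$
The integrand vanishes unless $|\sigma-V|\le2\lambda+|V-\widehat V|$, and this bound is at most $C$ in both cases. On that set, $|\phi^\sigma-\phi_*|$ is bounded by $2\|\phi\|_\infty$, and also by $\mu(|X|/T+C)$. Both estimates follow.

*Proof of (3.7).* The function $\Theta_0=\theta*H'$ is odd and satisfies $|\Theta_0'|\le C\langle V\rangle^{-2}$. As $H'$ is even, Taylor's formula gives $|\Theta_0-\theta|\le C\langle V\rangle^{-3}$. These facts imply (3.7). Finally, the Fourier transform of $\theta$ is $-i\pi\,\mathrm{sgn}(\xi)e^{-\lambda|\xi|}$, and $H'$ is a probability density. Hence the Fourier transform of $\Theta_0$ is bounded by $\pi$. ∎

## References

1. N. J. Balmforth, D. del-Castillo-Negrete, W. R. Young, *Dynamics of vorticity defects in shear*, J. Fluid Mech. 333 (1997).
2. F. Baudoin, *Bakry–Émery meet Villani*, J. Funct. Anal. 273 (2017).
3. J. Bedrossian, P. Germain, N. Masmoudi, *Stability of the Couette flow at high Reynolds numbers in two dimensions and three dimensions*, Bull. Amer. Math. Soc. 56 (2019).
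4. J. Bedrossian, N. Masmoudi, V. Vicol, *Enhanced dissipation and inviscid damping in the inviscid limit of the Navier–Stokes equations near the two dimensional Couette flow*, Arch. Ration. Mech. Anal. 219 (2016).
5. J. Bedrossian, V. Vicol, F. Wang, *The Sobolev stability threshold for 2D shear flows near Couette*, J. Nonlinear Sci. 28 (2018).
6. J.-Y. Chemin, *Persistance de structures géométriques dans les fluides incompressibles bidimensionnels*, Ann. Sci. École Norm. Sup. 26 (1993).
7. R. Danchin, *Poches de tourbillon visqueuses*, J. Math. Pures Appl. 76 (1997).
8. R. Danchin, X. Zhang, *Global persistence of geometrical structures for the Boussinesq equation with no diffusion*, Comm. Partial Differential Equations 42 (2017).
9. M. Coti Zelati, *Stable mixing estimates in the infinite Péclet number limit*, J. Funct. Anal. 279 (2020).
10. F. Hérau, *Short and long time behavior of the Fokker–Planck equation in a confining potential and applications*, J. Funct. Anal. 244 (2007).
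11. H. Li, N. Masmoudi, W. Zhao, *A dynamical approach to the study of instability near Couette flow*, Comm. Pure Appl. Math. 77 (2024).
12. N. Masmoudi, W. Zhao, *Enhanced dissipation for the 2D Couette flow in critical space*, Comm. Partial Differential Equations 45 (2020).
13. N. Masmoudi, W. Zhao, *Stability threshold of two-dimensional Couette flow in Sobolev spaces*, Ann. Inst. H. Poincaré C 39 (2022).
14. J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).
15. D. Wei, Z. Zhang, *Nonlinear enhanced dissipation and inviscid damping for the 2D Couette flow*, Tunis. J. Math. 5 (2023).
16. D. Wei, Z. Zhang, H. Zhu, *Linear inviscid damping for the β-plane equation*, Comm. Math. Phys. 375 (2020).
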